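# Integral motives over a base and Voevodsky's base change conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Voevodsky defined a motivic Eilenberg–MacLane spectrum over any noetherian scheme using relative zero-cycles, and conjectured that it commutes with base change. This is known once all positive residue characteristics are inverted. We settle the integral problem. The conjecture is false: for every prime $p$ it fails on a normal variety in characteristic $p$, and so does the localization property for $DM$. It holds at every point with perfect residue field, in particular over $\mathbb Z$. In the cdh topology it holds without restriction, so integral cdh-motives have the six operations over all noetherian schemes of finite dimension. We also prove that over any base $DM$ is the category of modules over Voevodsky's spectrum. This is new even over $\mathbb F_p$.

## 1. Introduction

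Levine's comparison of motivic and classical stable homotopy theory [Le14] passes from spectra to algebraic cycles in two steps. First, slices are modules over the zero slice of the sphere. Second, in characteristic zero these modules are Voevodsky's motives. This paper studies the second step with integral coefficients over an arbitrary base.

All schemes are separated, and base schemes $S$ are noetherian of finite dimension. There are three standard categories of integral motives over $S$:

* $DM(S)$, built from Nisnevich sheaves with transfers [CD19, Def. 11.1.1];
* $DM_{\mathrm{cdh}}(S)$, built from cdh sheaves with transfers [CD15, §1];
* $\mathrm{Mod}(\mathbf H_S)$, the modules in $SH(S)$ over Spitzweck's spectrum $\mathbf H_S$, which is by definition pulled back from $\operatorname{Spec}\mathbb Z$ [Sp18].

The first two are defined by cycles, and the third has the six operations. Let $\mathbf V_S\in SH(S)$ be Voevodsky's spectrum, obtained from the unit of $DM(S)$ by forgetting transfers. The basic questions are these.

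1. Is $DM(S)$ the category of $\mathbf V_S$-modules?
2. Is $f^*\mathbf V_S\to \mathbf V_{S'}$ an equivalence for every $f:S'\to S$? This is Voevodsky's Conjecture 17 in [Vo02]; see also [CD19, §11.2].
3. Do the categories defined by cycles satisfy localization, and hence have the six operations? See the introduction of [CD15].

### Previous results

Röndigs and Østvær answered (1) for fields of characteristic zero [RØ08]. Hoyois, Kelly and Østvær treated perfect fields after inverting the characteristic [HKO17]. For schemes over a field, again with the characteristic inverted, Cisinski and Déglise proved (1) for regular schemes and (3) for $DM_{\mathrm{cdh}}$ [CD15].

The best result to date is due to Zhang [Zh26]. He proves base change and the module theorem over any $S$, provided that every positive residue characteristic is invertible in the coefficients. Over $\operatorname{Spec}\mathbb Z$ this requires rational coefficients.

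At the characteristic, Bachmann and Hopkins recently determined the motivic Steenrod algebra and proved the Hopkins–Morel equivalence [BH26]. Their method avoids cycles because of the difficulties caused by inseparability.

### Results

No prime is inverted below, and resolution of singularities is not assumed.

**Theorem A.** *For every $S$, the canonical functor $\mathrm{Mod}(\mathbf V_S)\to DM(S)$ is a symmetric monoidal equivalence. In particular, the Röndigs–Østvær theorem holds integrally over every field.*

**Theorem B.** *For every $S$, the cdh version of Voevodsky's spectrum is equivalent to $\mathbf H_S$. There is a symmetric monoidal equivalence*
$$\mathrm{Mod}(\mathbf H_S)\simeq DM_{\mathrm{cdh}}(S)$$
*compatible with pullback. Hence $DM_{\mathrm{cdh}}$ has the six operations, with localization, proper base change, the projection formula and purity for smooth morphisms.*

**Theorem C.** *If $s$ is a point of $S$ with perfect residue field, then $s^*\mathbf V_S\to\mathbf V_{s}$ is an equivalence. Consequently, if $S$ is essentially smooth over a scheme whose residue fields are all perfect, then $\mathbf V_S\simeq\mathbf H_S$ and $DM(S)\simeq DM_{\mathrm{cdh}}(S)$.*

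Theorem C applies, for example, to every smooth scheme over a field or over a ring of integers.

**Theorem D.** *Let $p$ be any prime and $K=\mathbb F_p(a,b)$. There is a normal affine variety $f:S\to\operatorname{Spec}K$ with a rational point $i:\operatorname{Spec}K\to S$ such that neither $f^*\mathbf V_K\to\mathbf V_S$ nor $i^*\mathbf V_S\to\mathbf V_K$ is an equivalence. Localization in $DM$ fails for $i$. Thus Voevodsky's Conjecture 17 is false.*

We make no claim about absolute purity or preservation of constructible objects.

### Methods and credit

Theorem A uses an algebraic version of the scanning map of Segal and McDuff.

For Theorem B we filter the cdh sheaf of effective cycles by degree, as Voevodsky did in characteristic zero [Vo04]. We analyze the layers by a version of Totaro's argument for symmetric powers of affine space (see [Gö01]). The new point is that all the relevant sheaves are controlled by their values on fields, where inseparability causes no trouble. The last step uses purity in the manner of Frankland and Spitzweck [FS].

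Theorem C combines Voevodsky's cancellation argument [Vo10], henselized simplices as in [Le07], and a form of Suslin's rational contractibility [Su03].

Theorem D starts from Merkurjev's example of a cycle with fractional specialization [SV00, §3.5]. We subtract two such cycles and detect the difference by a new invariant of logarithmic forms.

## 2. Conventions and quoted results

**Cycles.** Write $c(X/U)$ for the group $c_{\mathrm{equi}}(X/U,0)$ of [SV00], and put $L(X)(U)=c(U\times_SX/U)$. We use the following facts from [SV00, §3].

Relative cycles have compatible pullbacks, pushforwards and external products. Over a field they are the zero-cycles. A relative cycle $\alpha$ is determined by its generic fibres. Its support $|\alpha|$ is finite over $U$, and the support of a pullback lies in the preimage of $|\alpha|$. A finite flat $Z\to U$ has a class $[Z]$ compatible with pullback. Finally:

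(2.1) If the fibre of $\alpha\in c(X/U)$ at every point of $U$ is divisible by $p$, then $\alpha/p\in c(X/U)$.

Put $L(X/X')=L(X)/L(X')$, and extend the notation to smash products as usual. Write $G$ for the pointed scheme $(\mathbb G_m,1)$, or for the corresponding summand of $\mathbb G_m$ in finite correspondences. Write $G^n$ for its smash power.

**Spectra.** Let $\underline{SH}(S)$ and $\underline{DM}(S)$ be the versions of $SH(S)$ and $DM(S)$ built from all finite type $S$-schemes with the cdh topology. By definition, $DM_{\mathrm{cdh}}(S)\subset\underline{DM}(S)$ is the localizing subcategory generated by Tate twists of smooth schemes.

In both topologies, adding transfers is a symmetric monoidal functor $\gamma^*$. Its right adjoint $\gamma_*$ is conservative, preserves colimits, and is computed levelwise [CD19, §§10–11]. Thus $\gamma_*\gamma^*\Sigma^\infty Y$, for $Y$ a quotient of smooth schemes as above, is represented by the prespectrum
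$$\mathbf L(Y)=\big(L(Y\wedge(\mathbb P^1)^{\wedge n})\big)_{n\ge0}.$$
For $Y=S^0$ we obtain the commutative ring spectra $\mathbf V_S\in SH(S)$ and $\mathbf V^{\mathrm{cdh}}_S\in\underline{SH}(S)$. The spectrum $\mathbf V_S$ is also represented by the $\mathbb G_m$-prespectrum $(L(G^n))_n$, with abelian sheaves regarded as sheaves of Eilenberg–MacLane spectra.

We use the following results.

* **(Q1)** Let $i$ be a closed immersion with open complement $j$. In $SH$, and in its $S^1$-stable version $SH^{S^1}$, the sequence $j_\sharp j^*\to\mathrm{id}\to i_*i^*$ is a cofibre sequence and $i^*i_*\simeq \mathrm{id}$. On Nisnevich sheaves of spectra, $i_*$ is t-exact and preserves motivic equivalences [MV99]. Pullbacks to the points of $S$ are jointly conservative on $SH(S)$ [BH21, Prop. B.3].
* **(Q2)** The symmetric monoidal, colimit-preserving functor $\iota:SH(S)\to\underline{SH}(S)$ is fully faithful [Ci13, Kh].
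* **(Q3)** The unit identifies $\mathbf H_{\mathbb Z}$ with the zero slice $s_0(\mathbf 1)$ [BH21, Thm. B.4]. Over a perfect field $k$, it identifies both $\mathbf H_k$ and $\mathbf V_k$ with $s_0(\mathbf 1)$ [Vo04, Le08, Sp18].
* **(Q4)** For $i:\operatorname{Spec}\mathbb F_p\to\operatorname{Spec}\mathbb Z_{(p)}$, one has $i^!\mathbf H\simeq\Sigma^{-2,-1}\mathbf H_{\mathbb F_p}$ as modules [FS, §8].
* **(Q5)** The spectrum $\mathbf V$ commutes with essentially smooth base change [Ho15, Thm. 4.18]. Also, $DM(\mathbb Q)\simeq DM_{\mathrm{cdh}}(\mathbb Q)$ [CD15].

## 3. The module theorem

**Proposition 3.1.** *For every $A\in SH(S)$, the assembly maps*
$$\mathbf V_S\wedge A\to\gamma_*\gamma^*A,\qquad \mathbf V^{\mathrm{cdh}}_S\wedge\iota A\to\gamma_*\gamma^*\iota A$$
*are equivalences.*

*Proof.* The same proof works in both topologies. The objects $A$ for which the claim holds form a localizing subcategory, stable under smashing with invertible objects.

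A smooth scheme $X$ is Zariski-locally a closed subscheme, with trivial normal bundle, of an open subscheme $\Omega\subset\mathbb A^N_S$. In that case $\Omega/(\Omega-X)$ is a suspension of $X_+$, by homotopy purity. So it suffices to treat $A=\Sigma^\infty\Omega_+$.

Put $P=\mathbb P^N/\mathbb P^{N-1}$ and $\tau=\mathbb A^N/(\mathbb A^N-0)$. With $\Delta$ the diagonal, consider
$$c:\ \Omega_+\wedge P\longrightarrow\frac{\Omega\times\mathbb P^N}{\Omega\times\mathbb P^N-\Delta}\cong\frac{\Omega\times\Omega}{\Omega\times\Omega-\Delta}\cong\tau\wedge\Omega_+ .$$
The isomorphisms are Zariski excision, the last one for $(x,t)\mapsto(x-t,t)$. The first map is a motivic equivalence, since $\Omega\times\mathbb P^N-\Delta$ is a line bundle over $\Omega\times\mathbb P^{N-1}$. We obtain a commutative square
$$\begin{array}{ccc}
\mathbf L(S^0)\wedge\Omega_+\wedge P&\xrightarrow{\ a\wedge1\ }&\mathbf L(\Omega_+)\wedge P\\
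u\big\downarrow&&\big\downarrow v\\
\mathbf L(\tau)\wedge\Omega_+&\xrightarrow{\ a'\ }&\mathbf L(\tau\wedge\Omega_+).
\end{array}$$
The horizontal maps are assembly for $\Omega_+$. The map $u$ is $c$ followed by assembly for $\tau$. The map $v$ is assembly for $P$ followed by $\mathbf L(c)$. Since $\tau$ and $P$ are stably invertible, $u$ and $v$ are stable equivalences.

We construct a diagonal $\mathrm{sc}:\mathbf L(\Omega_+)\wedge P\to\mathbf L(\tau)\wedge\Omega_+$. Let $Y$ be smooth, $\alpha\in L(\Omega\times Y)(U)$ and $t\in\mathbb P^N(U)$. The image $Z$ of $|\alpha|$ in $\mathbb P^N_U$ is closed, because $|\alpha|$ is finite over $U$. Hence $U$ is covered by the open sets $U_1=t^{-1}(\Omega)$ and $U_2=U-t^{-1}(Z)$. Define a section of $L(\tau\wedge Y_+)\wedge\Omega_+$ by
$$\mathrm{sc}(\alpha,t)=(\alpha-t)\wedge t\ \text{ on }U_1,\qquad \mathrm{sc}(\alpha,t)=*\ \text{ on }U_2 ,$$
where $\alpha-t$ is the translate of $\alpha$ by $-t$. On $U_1\cap U_2$ this translate is supported in $(\mathbb A^N-0)\times Y$, so the two formulas agree.

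The construction commutes with pullback in $U$. It gives the base point if $\alpha=0$ or $t\in\mathbb P^{N-1}(U)$. Translation is additive in $\alpha$, natural in $Y$, and compatible with external products. Taking $Y=(\mathbb P^1)^n$ therefore gives a map of prespectra.

We have $\mathrm{sc}\circ(a\wedge1)=u$ and $a'\circ \mathrm{sc}=v$. Indeed, on $U_1$ both identities are the formula $(x,t)\mapsto(x-t,t)$, and on $U_2$ all terms are the base point. Thus $\mathrm{sc}$ has stable left and right inverses. It follows that $a\wedge1$, and hence $a$, is an equivalence. ∎

*Proof of Theorem A.* The right adjoint $DM(S)\to\mathrm{Mod}(\mathbf V_S)$ preserves colimits. By Proposition 3.1 the unit of the adjunction is an equivalence on free modules, hence on all modules. The right adjoint is also conservative, so the adjunction is an equivalence. ∎

## 4. Cycles in the cdh topology

In this section all sheaves are cdh sheaves on finite type $S$-schemes, and $L(X)$ is sheafified.

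### 4.1. Proper sheaves

For $\operatorname{Spec}R\to S$, put $\mathcal F(R)=\operatorname{colim}\mathcal F(Y)$, the colimit over maps from $\operatorname{Spec}R$ to finite type $S$-schemes $Y$. As $R$ ranges over henselian valuation rings, including fields, these functors form a conservative family of points [GK15].

Call $\mathcal F$ *proper* if $\mathcal F(R)\to\mathcal F(\operatorname{Frac}R)$ is bijective for all such $R$. Proper schemes give proper sheaves. Colimits, finite limits and images of proper sheaves are proper. The definition gives the following principle, which we use throughout.

(4.1) A map of proper sheaves is an isomorphism if it is bijective on all field-valued points. It factors through a proper subsheaf if it does so on all field-valued points.

Imperfect fields must be included here.

**Lemma 4.1.** *If $X$ is projective over $S$, then $L(X)$ is proper, and $L(X)(F)=Z_0(X_F)$ for every field $F$ over $S$.*

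*Proof.* Let $R$ be a henselian valuation ring with fraction field $F$, possibly $R=F$. In the colimit defining $L(X)(R)$, we may restrict to integral schemes dominated by $\operatorname{Spec}R$. Cycles are determined by their generic fibres, so $L(X)(R)\to Z_0(X_F)$ is injective.

A closed point of $X_F$ defines an $F$-point of some $\operatorname{Hilb}^d(X/S)$. This extends to an $R$-point by properness. Pulling back the universal cycle proves surjectivity. ∎

Let $n\geq1$, and point $\mathbb P^1$ at infinity. The sheaf $\mathcal K_n=L((\mathbb P^1)^{\wedge n})$ is proper, with $\mathcal K_n(F)=Z_0(\mathbb A^n_F)$. Pullback of sheaves along $f:S'\to S$ is exact and does not change values on henselian valuation rings over $S'$. So it preserves $\mathcal K_n$, and
$$f^*\mathbf V^{\mathrm{cdh}}_S\simeq\mathbf V^{\mathrm{cdh}}_{S'}.\tag{4.2}$$
We may therefore take $S=\operatorname{Spec}\mathbb Z$. The main task is to show that $\mathbf V^{\mathrm{cdh}}$ comes from $SH(\mathbb Z)$, and to identify it.

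Let $M_n^d\subset\mathcal K_n$ be the image of $\operatorname{Hilb}^d((\mathbb P^1)^n)$. Its $F$-points are the effective cycles of degree at most $d$ on $\mathbb A^n_F$. By (4.1), $M_n^1=(\mathbb P^1)^{\wedge n}$, and the sheaves $M_n=\bigcup_dM_n^d$ form a subprespectrum of commutative monoids.

**Lemma 4.2.** *The inclusion $(M_n)\to(\mathcal K_n)$ is a stable equivalence.*

*Proof.* The monoid $M_n$ is cancellative, with group completion $\mathcal K_n$. Hence $\mathcal K_n$ is the homotopy quotient of $M_n\times M_n$ by the diagonal action of $M_n$. Indeed, on stalks the components of the action category are filtered preorders, indexed by the group completion.

Passage from prespectra to spectra preserves finite products and geometric realizations. In a stable category every monoid $M$ for the cartesian product is grouplike. So the inclusion of the first factor $M\to(M\times M)_{hM}$ is an equivalence. ∎

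### 4.2. The layers of the degree filtration

Let $\mathcal W_w\subset\underline{SH}(\mathbb Z)$ be the localizing subcategory generated by the spheres $S^{a,b}$ with $b\ge w$. The Schubert cell structure gives $MGL\in\mathcal W_0$ and $MGL/\mathbf 1\in\mathcal W_1$.

Say that a pointed sheaf $\mathcal F$ has *weight $\ge w$* if $MGL\wedge\Sigma^\infty\mathcal F\in\mathcal W_w$. This property satisfies two-out-of-three in cofibre sequences. Lower bounds on weights add under smash products, since $MGL$ is a retract of $MGL\wedge MGL$.

**Proposition 4.3.** *For $n,d\ge1$, the sheaf $Z^n_d=M_n^d/M_n^{d-1}$ has weight $\ge n+d-1$.*

*Proof.* For $n=1$ we have $Z_d^1=\mathbb P^d/\mathbb P^{d-1}$. Assume the result for $n$.

*Step 1: configuration sheaves.* For a nonempty finite family $\mathbf e=(e_i)$ of positive integers, put $e=|\mathbf e|=\sum e_i$ and
$$P_{\mathbf e}=\prod_i\operatorname{Hilb}^{e_i}((\mathbb P^1)^n),$$
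with universal subschemes $W_i$. Call an $F$-point *good* if the $W_i$ are reduced, pairwise disjoint and contained in $\mathbb A^n_F$. We do not require them to be geometrically reduced. Call all other points *bad*.

The bad points are the field-valued points of a proper subsheaf $B_{\mathbf e}\subset P_{\mathbf e}$. To construct it, take the union of $M_n^{e-1}$ and the images of the maps
$$M_n^j\times M_n^{e-2j}\to M_n^e,\qquad(\beta,\beta')\mapsto2\beta+\beta',\qquad1\le j\le e/2.$$
Then take the preimage of this union under $\sum[W_i]:P_{\mathbf e}\to M_n^e$. Put $C_{\mathbf e}=P_{\mathbf e}/B_{\mathbf e}$.

*Step 2: every $C_{\mathbf d}$ has weight $\ge n$.* We induct on $|\mathbf d|$. Let $\mathbf d=(d_i)_{i\in I}$ and $Z=\bigwedge_iZ^n_{d_i}$. This sheaf has weight $\ge n$.

A non-base $F$-point $(\alpha_i)$ of $Z$ has a unique expression
$$\alpha_i=\sum_{\mathbf m}m_i[W_{\mathbf m}].$$
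Here $\mathbf m$ runs over a finite subset of $\mathbb N^I-\{0\}$, and $(W_{\mathbf m})$ is a good point of $P_{\mathbf e}$ for a family $\mathbf e=(e_{\mathbf m})$ with $\sum e_{\mathbf m}\mathbf m=\mathbf d$.

For each such family, the same formula defines a map $P_{\mathbf e}\to Z$. Let $\mathrm{Fil}_e\subset Z$ be the union of the base point and the images of these maps for $|\mathbf e|\le e$. Its non-base points are the tuples whose joint reduced support has degree at most $e$. A bad point of $P_{\mathbf e}$ maps into $\mathrm{Fil}_{|\mathbf e|-1}$. By (4.1),
$$\bigvee_{|\mathbf e|=e}C_{\mathbf e}\cong \mathrm{Fil}_e/\mathrm{Fil}_{e-1}.$$
Always $|\mathbf e|\le|\mathbf d|$. Equality holds for exactly one family, and for it $C_{\mathbf e}=C_{\mathbf d}$. The induction hypothesis and two-out-of-three finish this step.

*Step 3: adding a coordinate.* Let $\alpha$ be an effective cycle of degree $d$ on $\mathbb A^n_F\times\mathbb A^1$. Its pushforward to $\mathbb A^n_F$ is uniquely of the form $\sum_m m[W_m]$, where $(W_m)$ is a good point of some $P_{\mathbf e}$ with $\sum me_m=d$. Over a point $x\in W_m$, the cycle $\alpha$ is the divisor of a unique monic polynomial of degree $m$ over $F(x)$. This holds whether or not $F(x)/F$ is separable.

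Let $E\to P_{\mathbf e}$ be the vector bundle of rank $d$ parametrizing families $(f_m)$, with $f_m$ a monic polynomial of degree $m$ over $W_m$. We have shown that the cycles $\alpha$ of type $\mathbf e$ correspond bijectively to the $F$-points of $E$ over good points.

Let $\mathcal H\to P_{\mathbf e}$ be the projective scheme parametrizing families of subschemes $D_m\subset W_m\times\mathbb P^1$ of degree $me_m$. Let $\mathcal H^\circ$ be the open locus where every $D_m$ is flat over $W_m$ and avoids infinity. Then $E$ is the open and closed part of $\mathcal H^\circ$ where each $D_m\to W_m$ has constant degree $m$. Let $\Gamma$ be the closure of $E$ in $\mathcal H$, so that $\Gamma\cap\mathcal H^\circ=E$. The cycle $\sum[D_m]$ defines a map $\Gamma\to Z_d^{n+1}$.

Over a good point, flatness of $D_m\to W_m$ is automatic. So a point of $\Gamma-E$ over a good point meets infinity, and maps to the base point of $Z_d^{n+1}$.

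Filter $Z_d^{n+1}$ by the images of these maps for $|\mathbf e|\le e$. This is the filtration by the degree of the reduced support of the projection to $\mathbb A^n$. Points of $\Gamma$ over $B_{\mathbf e}$ map to filtration less than $|\mathbf e|$. By (4.1), the graded pieces are finite wedges of the sheaves
$$\Theta_{\mathbf e}=\Gamma\big/\big((\Gamma-E)\cup(\Gamma\times_{P_{\mathbf e}}B_{\mathbf e})\big).$$

Any two compactifications of $E$ over $P_{\mathbf e}$ are dominated by a third. So, by (4.1) again, we may replace $\Gamma$ by $\mathbb P(E\oplus\mathcal O)$ in this formula. This gives
$$\Theta_{\mathbf e}\cong\operatorname{Th}(E)/\operatorname{Th}(E|_{B_{\mathbf e}}).$$
For any sheaf $B\to P_{\mathbf e}$, the Thom class of $E$ defines a natural map
$$MGL\wedge\operatorname{Th}(E|_B)\to\Sigma^{2d,d}MGL\wedge B_+.$$
It is an equivalence, because both sides preserve colimits in $B$ and $E$ is locally trivial. Hence $MGL\wedge\Theta_{\mathbf e}\simeq\Sigma^{2d,d}MGL\wedge C_{\mathbf e}$. By Step 2, $Z^{n+1}_d$ has weight $\ge n+d$. ∎

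**Corollary 4.4.** *The cofibre $J$ of the unit $\mathbf 1\to\mathbf V^{\mathrm{cdh}}_{\mathbb Z}$ lies in $\mathcal W_1$.*

*Proof.* By Lemma 4.2, $J=\operatorname{colim}_n\Sigma^{-2n,-n}\Sigma^\infty(M_n/M_n^1)$. Proposition 4.3 gives $MGL\wedge J\in\mathcal W_1$.

The compatible maps $\mathbb P^d=\operatorname{Hilb}^d(\mathbb P^1)\to L(\mathbb P^1,\infty)$ orient $\mathbf V_{\mathbb Z}$. An orientation gives a unital map from $MGL$ [NSØ09]. Composing with $\iota\mathbf V\to\mathbf V^{\mathrm{cdh}}$, we see that $\mathbf V^{\mathrm{cdh}}$ is a retract of $MGL\wedge\mathbf V^{\mathrm{cdh}}\in\mathcal W_0$. So $J\in\mathcal W_0$. The cofibre sequence
$$J\to MGL\wedge J\to(MGL/\mathbf 1)\wedge J$$
now shows that $J\in\mathcal W_1$. ∎

### 4.3. Proof of Theorem B

By Corollary 4.4 and (Q2), $\mathbf V_{\mathbb Z}^{\mathrm{cdh}}=\iota \mathbf R$ for a commutative ring spectrum $\mathbf R\in SH(\mathbb Z)$. It is cellular and effective, and $s_0(\mathbf 1)\simeq s_0(\mathbf R)$. On effective spectra $s_0$ is a symmetric monoidal localization. So (Q3) gives a map of commutative ring spectra
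$$\epsilon:\mathbf R\to\mathbf H_{\mathbb Z}.$$
By (4.2), $\iota \mathbf R_S=\mathbf V_S^{\mathrm{cdh}}$ for every $S$. We get ring maps, natural in $S$,
$$\mathbf V_S\to \mathbf R_S\xrightarrow{\ \epsilon\ }\mathbf H_S.\tag{4.3}$$

Over a prime field the composite is a unital map between two copies of $s_0(\mathbf 1)$, hence an equivalence. Over $\mathbb Q$ the first map is an equivalence by (Q5). Thus $\epsilon$ is an equivalence over $\mathbb Q$, and it has a unital section over each $\mathbb F_p$.

Work over $\mathbb Z_{(p)}$, with closed point $i$, and let $C$ be the fibre of $\epsilon$. The canonical map $i^!\mathbf H\to i^*\mathbf H$ is zero, since by (Q4) it is a class in $H^{2,1}(\mathbb F_p,\mathbb Z)=0$. The functor $i^!$ preserves colimits and $\mathbf R$ is cellular, so $i^!(\mathbf H\wedge \mathbf R)\simeq i^!\mathbf H\wedge i^*\mathbf R$. Hence $i^!(\mathbf H\wedge \mathbf R)\to i^*(\mathbf H\wedge \mathbf R)$ is zero.

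Since $C$ vanishes on the generic point, $i^!(\mathbf H\wedge C)\to i^*(\mathbf H\wedge C)$ is an equivalence. By naturality, $i^*(\mathbf H\wedge C)\to i^*(\mathbf H\wedge \mathbf R)$ is zero. Therefore the composite
$$i^*C\to i^*\mathbf R\to\mathbf H_{\mathbb F_p}\wedge i^*\mathbf R$$
is zero. But both arrows are split monomorphisms. The first splits because $i^*\epsilon$ has a section. The second splits by applying that unital section and multiplying. So $i^*C=0$. By (Q1), $\epsilon$ is an equivalence, and $\mathbf V^{\mathrm{cdh}}_S\simeq\iota\mathbf H_S$ for every $S$.

Finally, consider the symmetric monoidal functors
$$\mathrm{Mod}(\mathbf H_S)\to\mathrm{Mod}_{\mathbf V_S^{\mathrm{cdh}}}(\underline{SH}(S))\to\underline{DM}(S).$$
They preserve colimits and commute with pullback. The first is fully faithful by (Q2). The second is fully faithful on the image of the first, by Proposition 3.1. The image of the composite is the localizing subcategory generated by twists of smooth schemes, which is $DM_{\mathrm{cdh}}(S)$. The six operations are transported from $\mathrm{Mod}(\mathbf H)$; see [CD19, §7.2] and [Sp18]. ∎

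**Remark 4.5.** The proof shows that $\mathbf H_{\mathbb Z}$ is cellular, without using [BH26]. By the criterion in [FS, §7], this gives a second proof of Bachmann and Hopkins's computation of the mod $p$ dual Steenrod algebra in characteristic $p$.

## 5. Perfect residue fields

A *pretheory* over a field $k$ is a presheaf $h$ of abelian groups on smooth $k$-schemes, additive on disjoint unions, with homomorphisms
$$c(X/U)\to\operatorname{Hom}(h(X),h(U))$$
for all smooth relative curves $X\to U$. These must commute with base change and send a section to pullback along it. Put $h_{-1}(U)=\operatorname{coker}(h(U\times\mathbb A^1)\to h(U\times\mathbb G_m))$. We use the following consequence of Voevodsky's Gersten resolution [Vo00, §4, in particular 4.34 and 4.37].

**(Q6)** Let $h$ be a homotopy invariant pretheory over a perfect field. Then $h_{\mathrm{Zar}}$ is homotopy invariant. If $(h_{-1})_{\mathrm{Zar}}=0$, then $h_{\mathrm{Zar}}(U)=\bigoplus_\eta h(\eta)$, the sum over the generic points of $U$.

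This is the only place in this section where perfectness is used.

By (Q5), to prove the first assertion of Theorem C we may assume that $S$ is henselian local, with closed point $i:\operatorname{Spec}k\to S$ and $k$ perfect. Put
$$C_n=\operatorname{cofib}\big(i^*L_S(G^n)\to L_k(G^n)\big)\in SH^{S^1}(k).$$
It suffices to show that every $C_n$ is zero.

For a smooth affine $S$-scheme $U$, let $U_0$ be its closed fibre and $U^h$ its henselization along $U_0$. Put $L^h(X)(U)=\operatorname{colim}L(X)(U')$, the colimit over affine étale neighbourhoods $U'$ of $U_0$. A scheme finite over $U^h$ is henselian along its closed fibre. So supports of correspondences lift uniquely to étale neighbourhoods, and $L^h(X)$ has transfers. Define
$$D_n(U)=\operatorname{cone}\big(L^h(G^n)(U\times\Delta^\bullet)\to L_k(G^n)(U_0\times\Delta^\bullet)\big),\qquad h_{n,j}(U)=H_jD_n(U).$$
The presheaves $h_{n,j}$ are homotopy invariant, by the usual simplicial argument.

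**Lemma 5.1.** *Each $h=h_{n,j}$ has the form $U\mapsto h(U_0)$ for a homotopy invariant pretheory over $k$.*

*Proof.* We use Elkik's theorems [El73]: over a henselian pair, smooth affine schemes and their sections lift. Two lifts of a section over $U_0$ are joined by a lift of the constant homotopy over $(U\times\mathbb A^1)^h$. To see this, lift from the closed subscheme $U_0\times\mathbb A^1\cup U^h\times\{0,1\}$.

The complex $D_n(U)$ depends only on $U^h$. Homotopy invariance therefore shows that $h$ descends to a presheaf on smooth affine $k$-schemes. Extend it to all smooth $k$-schemes $X$ by $h(X)=\lim h(Y)$, the limit over smooth affine $Y\to X$. If $J\to X$ is an affine Jouanolou torsor, each $Y\to X$ lifts to $J$ uniquely up to homotopy. So $h(X)=h(J)$, and the extension is homotopy invariant.

It suffices to define transfers for a smooth curve $X_0\to U_0$ with $U_0$ affine. The group $c(X_0/U_0)$ is the group completion of the monoid of effective Cartier divisors $Z$ that are finite over $U_0$.

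First suppose that $X_0$ is affine. After replacing $U$ by an étale neighbourhood, lift $X_0$ to a smooth affine curve $X\to U$. The scheme $\operatorname{Hilb}^d(X/U)$ is smooth and affine. So $Z$ lifts to a finite flat divisor $\widetilde Z$ over $U^h$, uniquely up to homotopy. Composition with $[\widetilde Z]$ gives a map $h(X_0)\to h(U_0)$.

Sums and pullbacks of lifts are lifts. So these maps are additive in $Z$ and commute with base change, and for a section they give pullback. They are also compatible with replacing $X_0$ by an affine étale neighbourhood of $Z$, with any choice of lift of that neighbourhood. Indeed, by Nakayama's lemma a lift of $Z$ there maps isomorphically onto a lift in $X$. In particular, the maps do not depend on the choice of $X$.

For general $X_0$, use any affine étale neighbourhood of $Z$; two choices are compared by their fibre product. To see that one exists, take an affine Jouanolou torsor $J\to X_0$ and a section $\sigma$ over the affine scheme $Z$. The conormal sheaf of $\sigma(Z)$ in $J_Z$ is $\sigma^*\Omega_{J/X_0}$. Lift the surjection from $\Omega_{J/X_0}$ onto it to a map into the ideal of $\sigma(Z)$ in $J$. The zero scheme of this map is étale over $X_0$ along $\sigma(Z)$, and a principal open subset of it is the required neighbourhood. ∎

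**Lemma 5.2.** *For $n\ge1$, one has $(h_{n,j})_{-1}\cong h_{n-1,j}$.*

*Proof.* We show that for smooth affine $X$ and $U$, the map
$$-\otimes\mathrm{id}_G:\ L^h(X)(U\times\Delta^\bullet)\to L^h(X\otimes G)\big((U\times\Delta^\bullet)\otimes G\big)\tag{5.1}$$
is a quasi-isomorphism. Applying this over $S$ and over $k$ proves the lemma. We adapt the proof in [Vo10].

Let $f\in L(X\times\mathbb G_m)(W)$, where $W$ is an affine étale neighbourhood of the closed fibre of $U\times\mathbb G_m$. Let $t$ and $g$ be the source and target $\mathbb G_m$-coordinates. Regard $f$ as a relative one-cycle over $U$.

On the closed fibre of $|f|$, both $g$ and $g^{-1}$ are integral over $\mathcal O(U_0)[t^{\pm1}]$. Substitute $g=t^N$ in their integral equations. For large $N$ this shows that $t$ and $t^{-1}$ are integral over $\mathcal O(U_0)$ on the locus $t^N=g$. Thus the closed fibres of
$$|f|\cap\{t^N=1\}\qquad\text{and}\qquad|f|\cap\{t^N=g\}$$
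are finite over $U_0$. After shrinking $W$, both schemes are quasi-finite over $U$.

By [Vo10, §3], the intersections of $f$ with these two divisors are relative zero-cycles, compatible with base change. Over $U^h$, each of the two schemes splits uniquely into a finite part and a part with empty closed fibre. This follows from Zariski's main theorem and lifting of idempotents. Push the finite parts of the two cycles forward to $X$, and let $\rho_N(f)\in L^h(X)(U)$ be the first minus the second.

On any finite set of cycles, $\rho_N$ is defined for large $N$. It is additive and commutes with base change in $U$, hence with the simplicial differential. It satisfies
$$\rho_N(f\otimes\mathrm{id}_G)=f,\qquad\rho_N(\mathrm{id}_G\otimes f)=\mathrm{id}_G\otimes\rho_N(f),$$
where $\rho_N$ acts on the last factor. For the first identity, $\mathrm{id}_G$ is the identity of $\mathbb G_m$ minus the constant map $1$. These contribute $N-(N-1)=1$ and $0$ respectively. The second identity follows from base change and pushforward.

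The first identity shows that (5.1) is injective on homology. The transposition of $G\otimes G$ is $\mathbb A^1$-homotopic to $-1$ through finite correspondences [Vo10, Lemma 4.8]. So for a homology cycle $f$ in the target of (5.1), the cycle $f\otimes\mathrm{id}_G$ is homologous to its conjugate by the transposition. Applying $\rho_N$ for large $N$ shows that $f$ is homologous to $\rho_N(f)\otimes\mathrm{id}_G$. ∎

Let $\mathcal B\subset SH^{S^1}(k)$ be the localizing subcategory generated by the quotients $Y/Y'$, for $Y$ smooth and $Y'\subset Y$ dense open. It is a tensor ideal.

**Lemma 5.3.** *For $n\ge1$, the object $C_n$ lies in $\mathcal B$.*

*Proof.* It suffices to show that $i^*L_S(G^n)\in\mathcal B$, since the case $S=\operatorname{Spec}k$ then handles $L_k(G^n)$.

Call a map of presheaves of spaces a *birational equivalence* if $i^*\Sigma^\infty(-)_+$ sends it to an equivalence modulo $\mathcal B$. Such maps are closed under homotopy colimits and finite products.

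Let $E(X)\subset L(X)$ be the presheaf of effective cycles. The support of an effective cycle commutes with base change. Indeed, every point of the support is reached from a generic point of the support by a discrete valuation ring, and no cancellation occurs in specialization.

For $X=\mathbb A^n$ or $\mathbb G_m^n$ and $U$ affine, $L(X)(U)$ is the group completion of $E(X)(U)$. This holds because any finite support lies in a finite flat subscheme $\{P_1(x_1)=\dots=P_n(x_n)=0\}$. Here the $P_r$ are monic, with unit constant terms in the case of $\mathbb G_m^n$.

Consider the translation map
$$E(\mathbb G_m^n)\times\mathbb A^n\to E(\mathbb A^n),\qquad(\alpha,t)\mapsto\alpha-t.$$
Its pullback along a section $\beta:U\to E(\mathbb A^n)$ is the open subscheme of $U\times\mathbb A^n$ on which $|\beta|+t\subset\mathbb G_m^n$. This is dense in every fibre over $U$, so its projection to $U$ is a birational equivalence. Taking the colimit over $\beta$, the translation map is a birational equivalence. Hence so is the inclusion $E(\mathbb G_m^n)\to E(\mathbb A^n)$.

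The same follows for the iterated bar constructions $B^mE$, and therefore for the Eilenberg–MacLane spectra $\operatorname{colim}_m\Sigma^{-m}\Sigma^\infty B^mE$ of the group completions. Thus
$$i^*L(\mathbb G_m^n)\to i^*L(\mathbb A^n)\simeq i^*L(S)$$
has fibre in $\mathcal B$. The object $i^*L(G^n)$ is a summand of that fibre. ∎

*Proof of Theorem C.* First we check that $i^*D_n\simeq C_n$. The map $L\to L^h$ is an isomorphism on Nisnevich stalks at points of closed fibres. Its cone is therefore extended by zero from the complement of the closed point, and is killed by $i^*$. Inserting $\Delta^\bullet$ is a motivic equivalence, and $i^*i_*\simeq\mathrm{id}$. This proves the claim.

We now show by induction on $n$ that $C_n=0$ and that $(h_{n,j})_{\mathrm{Zar}}=0$ for all $j$. For $n=0$ the complex $D_0$ is acyclic, since $U^h$ and $U_0$ have the same locally constant functions.

Let $n\ge1$. By Lemmas 5.1 and 5.2 and (Q6), the sheaf $(h_{n,j})_{\mathrm{Zar}}$ is homotopy invariant and is given by the sum of its values at generic points. Such a sheaf is a Nisnevich sheaf with no higher cohomology. So the Nisnevich sheafification $\widetilde D_n$ of $D_n$ satisfies
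$$H_j\widetilde D_n(U)=\bigoplus_{\eta\ \text{generic in }U_0}h_{n,j}(\eta).\tag{5.2}$$
It is $\mathbb A^1$-invariant and vanishes when $U_0$ is empty. By (Q1), $\widetilde D_n\simeq i_*C_n$.

Smooth affine $k$-schemes and their open subschemes lift to $S$. So (5.2) and Zariski descent show that $C_n$ sends dense open immersions to equivalences. In other words, $C_n$ is right orthogonal to $\mathcal B$. By Lemma 5.3 it is zero, and (5.2) completes the induction.

This proves the first assertion. Over any field, the map $\mathbf V\to\mathbf H$ of (4.3) is an equivalence, by (Q5) and the case of prime fields. If all residue fields of $S$ are perfect, the map $\mathbf V_S\to\mathbf H_S$ is therefore an equivalence at every point, hence an equivalence by (Q1). Essentially smooth schemes over $S$ are covered by (Q5). The comparison of categories follows from Theorems A and B. ∎

## 6. The counterexample

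### 6.1. The variety and the cycle

Let $P=\mathbb P^2_{\mathbb F_p}$, with coordinates $[u:v:w]$, and put
$$\mathcal Q=\{w^p=au^p+bv^p\}\subset\mathbb G_m^2\times P,$$
where $a,b$ are the coordinates of $\mathbb G_m^2$. The scheme $\mathcal Q$ is open in an affine line bundle over $P-\{[0:0:1]\}$. So it is smooth and geometrically integral over $\mathbb F_p$. Let $Q$ be its generic fibre over $\mathbb G_m^2$, a regular plane curve over $K=\mathbb F_p(a,b)$.

Let $z(a,b)$ be the cycle of the finite flat subscheme $\{x^p=a,\ y^p=b\}$ of a second copy of $\mathbb G_m^2$. It has degree $p^2$. At an $F$-point of $\mathcal Q$, the relation $w=ua^{1/p}+vb^{1/p}$ gives $[F(a^{1/p},b^{1/p}):F]\le p$. So the fibre of $z(a,b)$ there is divisible by $p$. By (2.1),
$$\zeta=z(a,b)/p\in L(\mathbb G_m^2)(\mathcal Q).$$

On $Q\times_{\mathbb F_p}\mathcal Q$, write $a',b'$ for the coordinates from the second factor. Let $\ell\subset\mathcal O^9$ be the tautological line of the Segre embedding $P\times P\subset\mathbb P^8$. Let $\widetilde S\to Q\times\mathcal Q$ parametrize pairs of $9\times9$ matrices $M_1,M_2$ such that
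$$\operatorname{im}M_1,\ \operatorname{im}M_2\subset\ell,\qquad\operatorname{trace}M_1=a'-a,\qquad\operatorname{trace}M_2=b'-b.$$
This is an affine bundle. So $\widetilde S$ is integral and essentially smooth over $\mathbb F_p$.

The map $\widetilde S\to\mathbb G_{m,K}^2\times\operatorname{Mat}_9^2$ given by $(a',b',M_1,M_2)$ is projective. It is a closed immersion away from the locus $M_1=M_2=0$, because a nonzero $M_r$ determines $\ell$. The preimage of that locus is
$$T=Q\times_KQ,\qquad\text{and}\qquad\Gamma(T,\mathcal O)=K.$$
Put $S=\operatorname{Spec}\Gamma(\widetilde S,\mathcal O)$. By Stein factorization, $S$ is a normal affine $K$-variety. The map $T\to S$ factors through a rational point $i:s\to S$, and $\widetilde S-T\cong S-s$.

The cycle $z(a,b)-z(a',b')$ over $S$ has fibre zero at $s$. Its fibre at every other point is divisible by $p$, since that point lifts to $\widetilde S$ with the same residue field. Therefore
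$$\alpha=\frac{z(a,b)-z(a',b')}{p}\in L(\mathbb G_m^2)(S).$$
Although $\alpha$ specializes to zero at $s$, we will show that its class survives in $i^*\mathbf V_S$.

### 6.2. An operator on logarithmic forms

Differential forms are taken over $\mathbb F_p$ unless a base is indicated. For any morphism of $\mathbb F_p$-schemes, the inverse Cartier operator
$$\Phi:\Omega^n\to\mathcal H^n(\Omega^\bullet),\qquad g\,df_1\cdots df_n\mapsto g^p\prod_r f_r^{p-1}df_r,$$
is defined on relative forms. Call a form $\xi$ *logarithmic* if it is closed and $\Phi\xi=[\xi]$. This property is preserved by pullback and by passage to relative forms. Let $\nu^n$ be the sheaf of logarithmic $n$-forms.

**Proposition 6.1.** *For smooth $K$-schemes $X$ there are natural additive maps*
$$\delta:\nu^n(X\times_KT)\to\nu^n(X)$$
*with the following properties.*

1. *One has $\delta(1)=0$, and $\delta(\xi\wedge\eta)=\delta(\xi)\wedge\eta$ for $\eta\in\nu^*(X)$.*
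2. *Let $\omega\in\nu^2(Q)$ restrict to $d\log x\wedge d\log b$ at the point $\{v=0\}=\operatorname{Spec}K[x]/(x^p-a)$ of $Q$. Then*
$$\delta(\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega)=d\log a\wedge d\log b .$$

*Proof.* Put $Y=X\times_KQ$, with projection $q:Y\to P$. Let $X'=\{v=0\}\subset Y$, so that $X'=X[x]/(x^p-a)$.

*A trace.* Locally on $X$, every form on $X'$ can be written as
$$\sum_{r=0}^{p-1}x^r(\eta_r+d\log x\wedge\eta_r'),$$
with $\eta_r,\eta'_r\in\Omega^*_X$ unique modulo $da$. Define its trace to be $d\log a\wedge\eta_0'$. This map $\operatorname{tr}$ is right $\Omega_X^*$-linear, commutes with $d$, and vanishes on the image of $\mathcal O_{X'}\otimes\Omega^*_X$.

It also commutes with $\Phi$. Applying $\Phi$ and then $\operatorname{tr}$ gives $\sum_ra^r\,d\log a\wedge\Phi\eta'_r$, and the terms with $0<r<p$ are exact.

*A Frobenius neighbourhood.* Let $\mathrm{Fr}$ be the Frobenius of $P$, and put
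$$N=\{(y,t)\in Y\times P:\ \mathrm{Fr}(q(y))=\mathrm{Fr}(t)\}.$$
The equation of $Q$ involves only $p$-th powers of the coordinates. So $N$ is a closed subscheme of $Y\times_KQ=X\times_KT$.

Regard $N$ as a $P$-scheme through $t$. It is the base change of $\mathrm{Fr}\circ q:Y\to P$ along $\mathrm{Fr}$. Since $\mathrm{Fr}\circ q$ has zero differential,
$$\Omega^\bullet_{N/P}=\Omega_Y^\bullet\otimes_{\mathcal O_P}\mathrm{Fr}_*\mathcal O_P ,$$
where $\mathcal O_P$ acts on $\Omega_Y^\bullet$ through $\mathrm{Fr}\circ q$. Sorting monomials by their exponents modulo $p$ splits $\mathrm{Fr}_*\mathcal O_P$ as $\mathcal O_P$ plus line bundles $\mathcal O(-j)$ with $j\ge1$. Hence $\Omega^\bullet_{N/P}$ is the direct sum of the complex $\Omega_Y^\bullet$ and complexes $\Omega^\bullet_Y(-pj)$ with $j\geq1$.

We have two retractions
$$\sigma,\mu:\ \Omega^n_{N/P}=\Omega^n_Y\otimes_{\mathcal O_Y}\mathcal O_N\longrightarrow\Omega^n_Y .$$
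The map $\sigma$ is projection onto the first summand, and it commutes with $d$. The map $\mu$ restricts the coefficients in $\mathcal O_N$ to the graph of $q$.

Every function in the ideal of that graph has zero $p$-th power. So $\Phi\xi=\Phi(\mu\xi)$. If $\xi$ is logarithmic, applying $\sigma$ gives
$$d\sigma\xi=0,\qquad[\sigma\xi]=\Phi(\mu\xi)\ \text{ in }\mathcal H^n(\Omega_Y^\bullet).\tag{6.1}$$

*Global sections.* The differential of the equation of $Y\subset X\times P$ is $-(u^pda+v^pdb)$. Therefore
$$\Omega^1_Y=q^*\Omega^1_P\oplus\mathcal E,\qquad\mathcal E=(\mathcal O_Y\otimes\Omega^1_X)/(u^pda+v^pdb).$$
Locally on $X$, the forms $da,db$ are part of a basis of $\Omega_X^1$. So $\mathcal E\cong\mathcal O(p)\oplus\mathcal O^m$, and each exterior power of $\mathcal E$ is a sum of copies of $\mathcal O$ and $\mathcal O(p)$.

By the Euler sequence, $\Omega_P^r$ is a subbundle of a sum of copies of $\mathcal O(-r)$. For $r,j\ge1$, the bundle
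$$q^*\Omega^r_P\otimes(\Lambda^{n-r}\mathcal E)(-pj)$$
therefore embeds, locally on $X$, in a sum of line bundles of negative degree on $Q$. So it has no nonzero global sections on $Y$.

It follows that for a global section $\xi$ of $\Omega^n_{N/P}$, the difference $\xi-\sigma\xi$ lies in $\Lambda^n\mathcal E\otimes\mathcal O_N$. Hence $\mu\xi-\sigma\xi$ lies in $\Lambda^n\mathcal E$, which is the image of $\mathcal O_Y\otimes\Omega^n_X$. Its restriction to $X'$ has trace zero.

*The operator.* For $\xi\in\nu^n(X\times_KT)$, take its image in $\Omega^n_{N/P}$ and define
$$\delta(\xi)=\operatorname{tr}(\sigma\xi|_{X'})=\operatorname{tr}(\mu\xi|_{X'}).$$
Restrict (6.1) to $X'$ and take traces. This shows that $\delta(\xi)$ is closed and that $[\delta(\xi)]=\Phi\delta(\xi)$. So $\delta(\xi)$ is logarithmic. Naturality and property (1) are immediate from the construction.

For (2), take $X=\operatorname{Spec}K$. Then $\sigma(\mathrm{pr}_1^*\omega)=\omega$, and its restriction to $X'$ has trace $d\log a\wedge d\log b$. On the other hand, $\mathrm{pr}_2:N\to Q$ is a morphism over $P$, and $\Omega^1_{Q/P}\cong\mathcal O(p)$ has rank one. So the two-form $\mathrm{pr}_2^*\omega$ is zero in $\Omega^2_{N/P}$. ∎

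### 6.3. Proof of Theorem D

On essentially smooth $\mathbb F_p$-schemes one has $\mathbb Z/p(n)[n]\simeq\nu^n$ [GL00]. We use two consequences.

First, the sheaves $\nu^n$ on smooth $K$-schemes are strictly $\mathbb A^1$-invariant. With bonding maps $\xi\mapsto\xi\wedge d\log t$, they form a $\mathbb G_m$-$\Omega$-spectrum $\nu\in SH(K)$.

Second, on essentially smooth $\mathbb F_p$-schemes there are natural multiplicative class maps $\mathrm{cl}:L(G^n)\to\nu^n$. For $n=1$ the class map is $d\log$ of the norm.

Let $U$ be smooth over $S$, with fibre $U_0$ at $s$. Then $\widetilde U=U\times_S\widetilde S$ is essentially smooth over $\mathbb F_p$, and it contains $U_0\times_KT$. Define
$$\delta_n:\ L(G^n)(U)\to L(G^n)(\widetilde U)\xrightarrow{\ \mathrm{cl}\ }\nu^n(\widetilde U)\to\nu^n(U_0\times_KT)\xrightarrow{\ \delta\ }\nu^n(U_0).$$
These maps are additive and natural in $U$. A unit on $U$ restricts on $U_0\times_KT$ to a unit pulled back from $U_0$. So Proposition 6.1(1) shows that the $\delta_n$ commute with the bonding maps. They define a map $\mathbf V_S\to i_*\nu$, with adjoint
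$$\delta':i^*\mathbf V_S\to\nu .$$

*The map $\delta'$ is nonzero.* Put $\omega=\mathrm{cl}(\zeta)|_Q$. At the point $\{v=0\}$, with residue field $K(a^{1/p})$, the cycle $\zeta$ equals $[a^{1/p}]\times[\{y^p=b\}]$. So $\omega$ satisfies the hypothesis of Proposition 6.1(2).

On $\widetilde S$, the cycle $\alpha$ is the difference of the two pullbacks of $\zeta$. Its class therefore restricts on $T$ to $\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$. Hence
$$\delta_2(\alpha)=d\log a\wedge d\log b\ne0\quad\text{in}\quad\nu^2(K)=\pi_{-2,-2}\,\nu.$$

*The composite $\mathbf V_K=i^*f^*\mathbf V_K\to i^*\mathbf V_S\xrightarrow{\delta'}\nu$ is zero.* It is represented by the map of prespectra that sends a cycle $\beta$ over a smooth $K$-scheme to $\delta(1)\wedge\mathrm{cl}(\beta)=0$.

Consequently $\mathbf V_K\to i^*\mathbf V_S$ is not an equivalence, and neither is $f^*\mathbf V_K\to\mathbf V_S$. The composite $\mathbf V_K\to i^*\mathbf V_S\to\mathbf V_K$ is the identity, so $i^*\mathbf V_S\to\mathbf V_K$ is not an equivalence either.

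Finally, let $j:S-s\to S$ be the open complement. Suppose that $j_\sharp\mathbf 1\to\mathbf 1\to i_*\mathbf 1$ were a cofibre sequence in $DM(S)$. Applying $\gamma_*$ and Proposition 3.1 would give a cofibre sequence
$$j_\sharp j^*\mathbf V_S\to\mathbf V_S\to i_*\mathbf V_K .$$
Then $i^*\mathbf V_S\to\mathbf V_K$ would be an equivalence, a contradiction. ∎

By (Q5), spreading $S$ out gives a normal variety of finite type over $\mathbb F_p$ whose structure morphism also violates Conjecture 17.
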